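\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{them}{Theorem}[section]
\newtheorem{pro}[them]{Proposition}
\newtheorem{cor}[them]{Corollary}
\newtheorem{lem}[them]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[them]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\Pi_M}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leqc}{\preceq_C}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{On a martingale Brenier theorem in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beiglb\"ock and Juillet found cost functions on the real line whose optimal martingale transport is unique and, for a continuous initial law, concentrated on two graphs. In higher dimension, results of this type have required special marginals.

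For every $d$ we give an explicit cost function, of class $C^{1,\alpha}$ for all $\alpha<1$, with the following property. For any marginals on $\R^d$ in convex order, the first being absolutely continuous, the optimal martingale transport is unique and concentrated on $d+1$ graphs. In the plane the same holds for the maximization of $\mathbb E[\ip XY^2]$, and we show that this cost fails for $d\ge3$.

The main tool is a variational lemma along segments, which needs neither irreducibility nor dual optimizers. It also proves, in every dimension, the conjecture of Ghoussoub, Kim and Lim that optimizers for $\pm|x-y|$ send mass to extreme points only.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The martingale transport problem in $\R^d$}
A \emph{martingale transport plan}, or simply a \emph{plan}, is a finite measure $\pi(\mathrm dx,\mathrm dy)=\mu(\mathrm dx)\pi_x(\mathrm dy)$ on $\R^d\times\R^d$ with finite first moments, where $\pi_x$ is a probability measure with barycenter $x$. The plans with marginals $\mu$ and $\nu$ form a convex, weakly compact set $\M(\mu,\nu)$. By Strassen's theorem \cite{St} it is nonempty exactly when $\mu\leqc\nu$, that is, when $\int\phi\dd\mu\le\int\phi\dd\nu$ for all convex $\phi:\R^d\to\R$. Given a continuous cost function $c$, we consider the problem
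\[
\text{Minimize}\quad\int c\dd\pi\quad\text{subject to}\quad\pi\in\M(\mu,\nu).
\]
We call $\pi$ \emph{optimal} if $c\in L^1(\pi)$ and no plan with the same marginals and integrable cost is cheaper. We write $\lambda$ for Lebesgue measure, $V_x$ for the linear span of $\spt\pi_x-x$, and $Q_x$ for the orthogonal projection onto $V_x$.

Brenier's theorem \cite{Br} provides a single cost whose classical optimizer is unique and does not split mass, whenever $\mu\ll\lambda$. A martingale has to split mass: if $\nu$ lives on the vertices of a simplex and $\mu$ in its interior, every point is split into $d+1$ parts. The best structure one can ask for is therefore the following.

\begin{defi}
A plan $\pi$ is \emph{simplicial} if $\spt\pi_x$ is affinely independent for $\mu$-almost every $x$.
\end{defi}

\subsection{Summary of earlier results}
The starting point of this paper is the one-dimensional theorem of \cite[Theorem 1.7 and Corollary 1.6]{BJ}.

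\begin{them}[Beiglb\"ock--Juillet]\label{BJ}
Let $d=1$, $\mu\leqc\nu$ and $c(x,y)=h(y-x)$, where $h'$ is strictly convex. Assume that $c(x,y)\ge a(x)+b(y)$ with $a\in L^1(\mu)$, $b\in L^1(\nu)$, and that the minimal cost is finite. Then the left-curtain coupling is the unique optimizer. If $\mu$ has no atoms, it is concentrated on two graphs.
\end{them}

Henry-Labord\`ere and Touzi \cite{HT} extended this to costs whose derivative $c_{xyy}$ has a strict sign. For $d\ge2$ and distance costs, simplicial optimizers were obtained by Lim \cite{Li} for radially symmetric marginals, and by Ghoussoub, Kim and Lim \cite{GKL} for countably supported $\nu$. (The stretched Brownian motion of \cite{BBHK} is a different analogue of Brenier's map. It optimizes a nonlinear functional and its kernels are typically diffuse.)

Two conjectures for $\mu\ll\lambda$ are stated in \cite{GKL}. Conjecture 2 says that minimizers for $|x-y|$ are simplicial when $\mu\wedge\nu=0$. De March \cite{DM} disproved it. He also showed that, in even dimension, generic smooth costs have optimizers that split mass into $d+2$ parts. Conjecture 1 says that for $\pm|x-y|$ every point of $\spt\pi_x$ is extreme in $\conv(\spt\pi_x)$. It is proved in \cite{GKL} for $d=2$ and compactly supported $\nu$. For general $d$ it is proved there under dual attainment, under a subharmonic order condition, and at the points where $V_x=\R^d$.

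One obstacle is common to these questions. Martingales move inside the cells of a convex paving \cite{GKL,DT,OS}, and the cells may be lower dimensional. By the Nikodym sets of \cite{AKP}, Lebesgue measure can have Dirac conditional laws on a family of disjoint segments. For this reason the structure theorem of \cite{DM} \emph{assumes} that the conditional laws of $\mu$ on the cells are absolutely continuous.

\subsection{Simplicial optimizers: main results}
Let $\mathcal G$ be the countable family of functions $\cos\ip\eta\cdot$ and $\sin\ip\eta\cdot$ with $\eta\in\mathbb Q^d$. Fix a sequence $(j_n,g_n)_{n\ge1}$ that visits each element of $\{1,\dots,d\}\times\mathcal G$ infinitely often, the frequency of $g_n$ having norm at most $n$. Put
\begin{equation}\label{cstar}
c_*=\sum_{n\ge1}c_n,\qquad c_n(x,y)=\frac{n!}{4^{n^2}}\cos\bigl(2^{n^2}x_{j_n}\bigr)\,g_n(y).
\end{equation}
The gradient of $c_n$ has size $O(n!\,2^{-n^2})$ and Lipschitz constant $O(n!)$. Hence $c_*$ is bounded and of class $C^{1,\alpha}$ for every $\alpha<1$.

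In the rest of the introduction, $\mu\leqc\nu$ are probability measures on $\R^d$ with finite first moments, and $\mu\ll\lambda$.

\begin{them}[Martingale Brenier theorem]\label{main}
Let $c=c_*$, or more generally $c=c_0+\eps c_*$ with $c_0$ bounded and of class $C^2$ and $\eps>0$. Then $\M(\mu,\nu)$ contains exactly one optimal plan. It is simplicial, and so is concentrated on the graphs of $d+1$ Borel maps.
\end{them}

In particular Strassen's theorem can always be realized on $d+1$ graphs. More is true.

\begin{cor}\label{dense}
The simplicial plans are weakly dense in $\M(\mu,\nu)$.
\end{cor}

Brenier's map maximizes $\int\ip xy\dd\pi$. In the plane, squaring the integrand gives a martingale version.

\begin{them}[A polynomial cost]\label{square}
Let $c(x,y)=-\ip xy^2$ and let $\nu$ have a finite fourth moment.
\begin{enumerate}
\item If $d=2$, there is exactly one optimal plan. It is simplicial, and so is concentrated on three graphs.
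\item In any dimension, if $\pi$ is optimal, then $\spt\pi_x$ is affinely independent for $\mu$-almost every $x$ with $\dim V_x\in\{1,d\}$.
\item For every $d\ge3$ there are compactly supported $\mu\ll\lambda$ and $\nu$, and an optimal plan all of whose kernels have infinite support.
\end{enumerate}
\end{them}

Two features of Theorem \ref{BJ} cannot be kept when $d\ge2$. No $C^2$ cost of the form $h(y-x)$ has only simplicial optimizers. And it is not enough that $\mu$ has no atoms, or even that it vanishes on all sets of Hausdorff dimension less than $d$. Both facts are proved in Section \ref{sec:ex}. We do not know whether, for $d\ge3$, some $C^2$ cost has the property of $c_*$.

\subsection{A variational principle along segments}
The variational lemma of \cite{BJ} compares an optimizer with its finite rearrangements. It gives no information when the convex hulls of the supports $\spt\pi_x$ are pairwise disjoint. We complement it with Lemma \ref{var}, which exchanges mass between points of a common segment and repairs the barycenters by Strassen's theorem. Its first consequence is a first order condition with no hypothesis on the paving.

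\begin{them}\label{first}
Let $\pi\in\M(\mu,\nu)$ be optimal for a continuous cost $c$. Assume that $\nabla_xc$ exists and is continuous on an open set of full $\pi$-measure. Then, for $\mu$-almost every $x$, the map $y\mapsto Q_x\nabla_xc(x,y)$ agrees $\pi_x$-a.s.\ with an affine map.
\end{them}

Conditions of this form go back to \cite[Theorem 7.1]{BJ}, and appear in \cite{GKL,DM} under the restrictions described above. We deduce Conjecture 1 of \cite{GKL}.

\begin{them}\label{GKL}
Let $\pi\in\M(\mu,\nu)$ be optimal for $-|x-y|$, or let $\mu\wedge\nu=0$ and let $\pi$ be optimal for $|x-y|$. Then, for $\mu$-almost every $x$, $\spt\pi_x$ is the set of extreme points of $\conv(\spt\pi_x)$.
\end{them}

The same construction shows that the assumption made in \cite{DM} always holds.

\begin{them}\label{paving}
Almost every conditional law of $\mu$ on the cells of the De March--Touzi paving of $(\mu,\nu)$ is absolutely continuous with respect to the Lebesgue measure of its cell.
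\end{them}

\subsection{Organization of the paper}
Section \ref{sec:seg} collects some basic facts and constructs the segments. The variational lemma is proved in Section \ref{sec:var}, and Theorem \ref{main} with its corollary in Section \ref{sec:main}. Section \ref{sec:pav} treats the paving. Section \ref{sec:other} deals with differentiable costs, with $\pm|x-y|$ and with $-\ip xy^2$. The counterexamples are in Section \ref{sec:ex}.

\section{Construction of a family of segments}\label{sec:seg}

\subsection{Basic notions}
If $\pi$ is optimal and $\pi'\le\pi$ is a plan, then $\pi'$ is optimal, because an improvement of $\pi'$ would improve $\pi$. The next lemma is the half sum argument of \cite[Lemma 5.6]{BJ}.

\begin{lem}\label{half}
A simplicial plan is concentrated on $d+1$ Borel graphs. If all optimal plans in $\M(\mu,\nu)$ are simplicial, there is at most one.
\end{lem}
\begin{proof}
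For the first claim, apply the Lusin--Novikov theorem \cite[Theorem 18.10]{Ke} to the Borel set $\{(x,y):\pi_x(\{y\})>0\}$. If $\pi$ and $\pi'$ are optimal, so is $(\pi+\pi')/2$. Then $\pi_x$ and $\pi'_x$ live on a common affinely independent set and have the same barycenter, so they coincide.
\end{proof}

\begin{lem}[Localization]\label{loc}
Let the plan $\pi$ be concentrated on an open set $U$, written as an increasing union of compact sets $L_n$. There are Borel functions $0\le f_n\le\mathbf 1_{L_n}$ such that $f_n\pi$ is a plan and, for $\mu$-almost every $x$ and all $n\ge n(x)$, $f_n(x,\cdot)$ is positive on the section $(L_n)_x$.
\end{lem}
\begin{proof}
Let $k=k(x)$ be the first index for which the matrix
\[
M_x=\int_{(L_k)_x}(y-x)\otimes(y-x)\dd\pi_x(y)
\]
has range $V_x$. The vectors $b_n=\int_{(L_n)_x}(y-x)\dd\pi_x(y)$ lie in $V_x$ and tend to $0$. Invert $M_x$ on $V_x$ and put $\ell_n(y)=\ip{M_x^{-1}b_n}{y-x}$. If $n\ge k$ and $|\ell_n|\le1/2$ on $(L_k)_x$, set
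\[
f_n(x,\cdot)=\tfrac12\bigl(\mathbf 1_{(L_n)_x}-\ell_n\mathbf 1_{(L_k)_x}\bigr).
\]
Otherwise set $f_n(x,\cdot)=0$. In both cases $\int f_n(x,y)(y-x)\dd\pi_x(y)=0$.
\end{proof}

For large $n$, the kernel of $f_n\pi$ at $x$ is equivalent to $\pi_x|_{(L_n)_x}$, and its support has affine hull $x+V_x$. So two properties pass from these kernels to $\pi_x$: that the support is affinely independent, and that a given function is almost surely affine. When we prove them for optimal plans, we may assume that $\spt\pi$ is a compact subset of $U$. In that case we tacitly discard the $\mu$-null set of those $x$ for which $\{x\}\times\spt\pi_x\not\subseteq\spt\pi$.

\begin{lem}[Splitting]\label{split}
Let $\pi$ be a compactly supported plan and $g$ a bounded Borel function on $\spt\pi$. There are Borel kernels of probability measures $p_x,q_x\le2\pi_x$ with barycenter $x$ such that $\int g(x,\cdot)\dd(p_x-q_x)>0$ whenever $g(x,\cdot)$ is not $\pi_x$-a.s.\ affine.
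\end{lem}
\begin{proof}
Let $u_x$ be $g(x,\cdot)$ minus its orthogonal projection in $L^2(\pi_x)$ onto the affine functions. The projection is given by the pseudoinverse of the covariance matrix of $\pi_x$, so it is Borel in $x$. If $u_x=0$, take $p_x=q_x=\pi_x$. Otherwise take the two measures $(1\pm u_x/\|u_x\|_\infty)\pi_x$. The integral then equals $2\|u_x\|_2^2/\|u_x\|_\infty$.
\end{proof}

For a plan $\pi$ we define a positive Borel function by
\[
r(x)=\frac12\min\Bigl\{\int|\ip e{y-x}|\dd\pi_x(y):e\in V_x,\ |e|=1\Bigr\},
\]
with $r(x)=1$ if $V_x=\{0\}$.

\begin{lem}\label{short}
If $w\in V_x$ and $|w|\le r(x)$, then $\frac12(\delta_{x+w}+\delta_{x-w})\leqc\pi_x$.
\end{lem}
\begin{proof}
Let $\phi$ be convex, let $\ell_\pm$ be supporting affine functions of $\phi$ at $x\pm w$, and let $e=\nabla\ell_+-\nabla\ell_-$. From $2\phi\ge\ell_++\ell_-+|\ell_+-\ell_-|$ we get
\[
2\int\phi\dd\pi_x\ge\phi(x+w)+\phi(x-w)-\ip ew+\int|\ell_+-\ell_-|\dd\pi_x.
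\]
Centering a function at most doubles its $L^1$ norm. So the last integral is at least $\frac12\int|\ip e{y-x}|\dd\pi_x\ge r(x)|Q_xe|\ge\ip ew$.
\end{proof}

\subsection{Rearranging segments in the convex order}
Lemma \ref{short} attaches a segment $[x-w(x),x+w(x)]$ to each point $x$. These segments might form a Nikodym family. We replace them with segments that are smaller in the convex order and along which volume cannot collapse.

\begin{defi}
A triple $(K,C,w)$ is \emph{admissible} for a plan $\pi$ with first marginal $\mu$ if
\begin{itemize}
\item $K$ is compact, $\lambda(K)>0$, and $\mu\ge\delta\lambda|_K$ for some $\delta>0$;
\item $C\subseteq\R^d$ is compact and convex;
\item $w:K\to C$ is Borel, with $w(x)\in V_x$ and $|w(x)|\le r(x)$.
\end{itemize}
\end{defi}

If $\mu\ll\lambda$, every set of positive $\mu$-measure contains a set $K$ as in the first condition.

\begin{pro}\label{seg}
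For every admissible triple there are a measure $\Lambda(\mathrm dx,\mathrm dv)$ on $K\times C$ and a Borel kernel of probability measures $\kappa_u$ with barycenter $u$ such that
\begin{enumerate}
\item[(i)] the first marginal of $\Lambda$ is $\lambda|_K$;
\item[(ii)] for $|t|\le1/2$, the image of $\Lambda$ under $(x,v)\mapsto x+tv$ is at most $2^d\lambda$;
\item[(iii)] $\int\frac12(\kappa_{x+v}+\kappa_{x-v})\dd\Lambda=\int_K\pi_x\dd x$.
\end{enumerate}
\end{pro}

Volume estimates along segments are familiar from displacement interpolation \cite{Mc} and from the work of Caravenna and Daneri \cite{CD} on the faces of a convex function. We obtain one for each convex test function, and then combine them by a minimax argument.

\begin{proof}
Let $\mathcal L$ be the convex, weakly compact set of measures on $K\times C$ satisfying (i) and (ii). We look for $\Lambda\in\mathcal L$ with
\begin{equation}\label{order}
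\int[\phi(x+v)+\phi(x-v)]\dd\Lambda\le\int_K[\phi(x+w(x))+\phi(x-w(x))]\dd x
\end{equation}
for all convex $\phi$.

\emph{Step 1: one smooth convex function $\phi$.} Let
\[
\chi(v)=\int_{S^{d-1}}\Bigl(\ip\theta v-\max_{u\in C}\ip\theta u\Bigr)_+^3\dd\theta.
\]
This function is $C^2$, convex, nonnegative and coercive, and it vanishes exactly on $C$. Put $R(v)=n\chi(v)+|v|^2/n$. For $x\in\R^d$ let $v_n(x)$ be the unique minimizer of
\[
v\mapsto\phi(x+v)+\phi(x-v)+R(v).
\]
It solves $\nabla\phi(x+v)-\nabla\phi(x-v)+\nabla R(v)=0$. Write $A=D^2\phi(x+v_n)$, $B=D^2\phi(x-v_n)$ and $H=D^2R(v_n)>0$. By the implicit function theorem, $v_n$ is $C^1$ and $(A+B+H)Dv_n=B-A$. For $|t|\le1/2$ it follows that
\[
\det(\mathrm{Id}+tDv_n)=\frac{\det((1-t)A+(1+t)B+H)}{\det(A+B+H)}\ge2^{-d}.
\]
The map $x\mapsto z=x+tv_n(x)$ is also injective. Indeed, $v_n(x)$ is a critical point of the strictly convex function
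\[
v\mapsto\frac{\phi(z+(1-t)v)}{1-t}+\frac{\phi(z-(1+t)v)}{1+t}+R(v),
\]
so $z$ determines $v_n(x)$ and hence $x$. By the change of variables formula, $\Lambda_n=(\mathrm{Id},v_n)_\#\lambda|_K$ satisfies (i) and (ii).

For $x\in K$, comparison with $w=w(x)$ gives
\[
\phi(x+v_n)+\phi(x-v_n)+n\chi(v_n)\le\phi(x+w)+\phi(x-w)+|w|^2/n.
\]
The first two terms add up to at least $2\phi(x)$, so $\chi(v_n)\to0$ uniformly on $K$. Thus the $v_n$ are uniformly bounded on $K$. Any weak limit point of $(\Lambda_n)$ belongs to $\mathcal L$ and satisfies \eqref{order} for this $\phi$.

\emph{Step 2: all convex functions.} Let $F(\Lambda,\phi)$ be the left side of \eqref{order} minus the right side. It is affine and continuous in each variable, with locally uniform convergence for $\phi$. The smooth convex functions form a convex set and $\mathcal L$ is compact and convex. Sion's minimax theorem \cite{Si} and Step 1 give
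\[
\min_\Lambda\sup_\phi F=\sup_\phi\min_\Lambda F\le0.
\]
By mollification, a minimizing $\Lambda$ satisfies \eqref{order} for all convex $\phi$. With Lemma \ref{short} this yields
\[
\int\tfrac12(\delta_{x+v}+\delta_{x-v})\dd\Lambda\leqc\int_K\pi_x\dd x,
\]
and Strassen's theorem provides $\kappa$.
\end{proof}

Since $K$ is compact, (ii) implies
\begin{equation}\label{stay}
\Lambda(\{x+tv\notin K\})\le2^d\lambda\Bigl(\Bigl\{z:0<\operatorname{dist}(z,K)\le|t|\max_{v\in C}|v|\Bigr\}\Bigr)\longrightarrow0\qquad(t\to0).
\end{equation}

\section{The variational lemma along segments}\label{sec:var}

Fix an admissible triple for $\pi$, and $\Lambda,\kappa$ as in Proposition \ref{seg}. A \emph{subkernel} is a Borel family $(p_z)_{z\in K}$ of probability measures such that $p_z$ has barycenter $z$ and $p_z\le N\pi_z$ for some constant $N$.

Let $p,q$ be subkernels and let $\T\subseteq[0,1/2]$ be a finite set containing $0$. Given $(x,v)\in K\times C$, list the $s\in\T$ with $x+sv\in K$ as $0=s_1<\dots<s_m$, and put $z_i=x+s_iv$. Define
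\begin{equation}\label{S}
S[c](x,v)=\sum_{i=1}^{m-1}\int\frac{c(z_{i+1},y)-c(z_i,y)}{s_{i+1}-s_i}\dd(p_{z_i}-q_{z_{i+1}})(y).
\end{equation}
This is the change in cost when $z_i$ hands $p_{z_i}$ to its successor and receives $q_{z_{i+1}}$ in return, with weight $1/(s_{i+1}-s_i)$. With these weights the errors in the barycenters cancel, except at the two ends of the chain.

\begin{lem}[Variational lemma]\label{var}
Let $\pi\in\M(\mu,\nu)$ be compactly supported and optimal for a continuous cost $c$. Then, for all $\T$, $p$ and $q$,
\[
\int S[c]\dd\Lambda\ge-M,\qquad\text{where }M=16\,\lambda(K)\max_{K\times\spt\nu}|c|.
\]
\end{lem}
\begin{proof}
For $(x,v)\in K\times C$ consider the signed measures
\begin{align*}
\sigma&=\sum_{i=1}^{m-1}\frac{(\delta_{z_{i+1}}-\delta_{z_i})\otimes(p_{z_i}-q_{z_{i+1}})}{s_{i+1}-s_i},\\
\tau&=\frac{(\delta_{z_m}-\delta_x)\otimes(\kappa_{x+v}-\pi_{z_m})}{1-s_m}+2\,\delta_x\otimes(\kappa_{x+v}+\kappa_{x-v}-2\pi_x),
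\end{align*}
and let $\omega=\int(\sigma+\tau)\dd\Lambda$. We claim that $\pi+\eta\omega\in\M(\mu,\nu)$ for small $\eta>0$.

\emph{Marginals.} Both marginals of $\sigma$ vanish, and so does the first marginal of $\tau$. The second marginal of $\tau$ integrates to zero by (iii).

\emph{Barycenters.} Recall that $z_1=x$. For a bounded Borel function $f$,
\[
\int f(z)(y-z)\dd\sigma(z,y)=-(f(z_m)-f(x))\,v=-\int f(z)(y-z)\dd\tau(z,y).
\]

\emph{Positivity.} Since $1/(1-s_m)\le2$, the total coefficient of $\delta_x\otimes\kappa_{x+v}$ in $\tau$ is nonnegative. Hence $\sigma+\tau\ge-N'\sum_i\delta_{z_i}\otimes\pi_{z_i}$, with $N'$ depending only on $\T,p,q$. By (ii),
\[
\omega\ge-N'|\T|\,2^d\int_K\delta_z\otimes\pi_z\dd z\ge-N'|\T|\,2^d\delta^{-1}\pi.
\]
This proves the claim, and optimality gives $\int c\dd\omega\ge0$.

Now $\int c\dd\sigma=S[c]$. The measure $\tau$ has total variation at most $16$, and by (iii) it is concentrated on $K\times\spt\nu$ for $\Lambda$-almost all $(x,v)$. The lemma follows.
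\end{proof}

The bound does not depend on the length of the chain. So a fixed gain per exchange is impossible.

\begin{cor}\label{nogain}
In the setting of Lemma \ref{var}, there are no subkernels $p,q$ and numbers $\theta,t_0>0$ such that every summand of \eqref{S} is at most $-\theta$ whenever $\T\subseteq[0,t_0]$.
\end{cor}
\begin{proof}
Take $\T=\{0,t,\dots,Nt\}$ and let $t\to0$. By \eqref{stay}, the sum has $N$ terms outside a set whose $\Lambda$-measure tends to $0$. We would get $N\theta\lambda(K)\le M$ for every $N$.
\end{proof}

\section{Existence and uniqueness of the simplicial optimizer}\label{sec:main}

If a kernel can be split, we use its two halves alternately on the crests and troughs of one term $c_n$ of \eqref{cstar}. The gain is of the order of the second derivative of $c_n$, and this dominates all other terms.

\begin{proof}[Proof of Theorem \ref{main}]
An optimal plan exists because $c$ is bounded and continuous. By Lemmas \ref{half} and \ref{loc}, it suffices to prove that a compactly supported optimal plan $\pi$ with absolutely continuous first marginal is simplicial. We denote its marginals by $\mu,\nu$ again and show:
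\begin{equation}\label{claim}
\text{each }g\in\mathcal G\text{ is $\pi_x$-a.s.\ affine, for $\mu$-almost every }x.
\end{equation}
This is enough. The span of $\mathcal G$ is dense in $L^2(\pi_x)$, by uniqueness of the Fourier transform. So \eqref{claim} gives $\dim L^2(\pi_x)=\dim V_x+1$. Then $\spt\pi_x$ consists of $\dim V_x+1$ points with affine hull $x+V_x$, and they are affinely independent.

\emph{Step 1: choice of the exchanges.} Suppose that \eqref{claim} fails for $g$, and take $p,q$ from Lemma \ref{split}. We have $V_x\ne\{0\}$ wherever $g$ is not a.s.\ affine. By countable decomposition we find an index $j$, numbers $\gamma\in\R$ and $\theta,\rho,\delta>0$, and a compact set $K$ with $\lambda(K)>0$ and $\mu\ge\delta\lambda|_K$, such that on $K$
\[
\int g\dd p_x\ge\gamma+\theta,\qquad\int g\dd q_x\le\gamma,\qquad|Q_xe_j|\min(r(x),1)\ge\rho.
\]
Put $w(x)=\rho\,Q_xe_j/|Q_xe_j|^2$ and $C=\{v:v_j=\rho,\ |v|\le1\}$. This is an admissible triple. Take $\Lambda$ from Proposition \ref{seg}. By \eqref{stay} there is $t_0\in(0,1/2]$ with $\Lambda(\{x+tv\notin K\})\le\lambda(K)/8$ for $0\le t\le t_0$.

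Let $n$ tend to infinity along the indices with $(j_n,g_n)=(j,g)$. Write $f(z)=\cos(2^{n^2}z_j)$, and choose $h$ so that $2^{n^2}\rho h$ is half the period of the cosine. Then $4^{n^2}h^2$ does not depend on $n$, and
\[
f(x+khv)=(-1)^kf(x)\qquad(v\in C,\ k\in\mathbb Z).
\]
Let $N=\lfloor t_0/h\rfloor$ and $\T=\{0,h,\dots,Nh\}$. Define a subkernel by $R_z=p_z$ if $f(z)>0$ and $R_z=q_z$ otherwise. We use $R$ for both subkernels in \eqref{S}. Note that $S[c]$ is linear in $c$.

\emph{Step 2: the term $c_n$.} With $G(z)=\int g\dd R_z$ we have
\[
S[c_n]=-\frac{n!}{4^{n^2}}\sum_{i=1}^{m-1}\frac{(f(z_{i+1})-f(z_i))(G(z_{i+1})-G(z_i))}{s_{i+1}-s_i}.
\]
If $f(z_{i+1})=f(z_i)$, the numerator is zero. If $f(z_{i+1})=-f(z_i)$, it is at least $2\theta|f(x)|$. Keeping only the terms with $s_{i+1}-s_i=h$, we obtain
\[
S[c_n]\le-\frac{2\theta\,n!}{4^{n^2}h}\sum_{k=0}^{N-1}|f(x)|\,\mathbf 1_K(x+khv)\,\mathbf 1_K(x+(k+1)hv).
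\]
Each of these $N$ summands has $\Lambda$-integral at least $\int_Kf^2\dd x-\lambda(K)/4$. By the Riemann--Lebesgue lemma this tends to $\lambda(K)/4$. Moreover $N/(4^{n^2}h)$ has a positive limit. So there is $a>0$ such that
\[
\int S[c_n]\dd\Lambda\le-a\,n!\qquad\text{for large }n.
\]

\emph{Step 3: the lower frequencies.} Let $c'=c_0+\eps\sum_{1\le k<n}c_k$. On $\conv K\times\spt\nu$, its first and second derivatives in $x$ are bounded by some $B=O((n-1)!)$. Let $D_i(y)$ be the $i$th difference quotient of $c'$ in \eqref{S}, and put $D_0=D_m=0$. Summation by parts gives
\[
S[c']=\sum_{i=1}^m\int(D_i-D_{i-1})\dd R_{z_i}.
\]
We have $|D_i|\le B$, and $|D_i-D_{i-1}|\le B(s_{i+1}-s_{i-1})$ for $1<i<m$. Hence $|S[c']|\le3B=o(n!)$.

\emph{Step 4: the higher frequencies.} The function $c''=\sum_{k>n}c_k$ has supremum norm $O((n+1)!\,4^{-(n+1)^2})$. The sum \eqref{S} has at most $1/h$ terms, with denominators at least $h$. Hence
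\[
|S[c'']|\le4\|c''\|_\infty/h^2=O((n+1)!\,4^{-2n})=o(n!).
\]

Altogether $\int S[c]\dd\Lambda\le-\eps a\,n!+o(n!)\to-\infty$. This contradicts Lemma \ref{var}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Fix $\pi^0\in\M(\mu,\nu)$, smooth compactly supported functions $f_1,\dots,f_l$, and $\eps>0$. Put $a_k(\pi)=\int f_k\dd(\pi-\pi^0)$, and let $\pi$ minimize $\sum_ka_k(\pi)^2+\eps\int c_*\dd\pi$ over $\M(\mu,\nu)$. Comparison with $\pi^0$ gives $\sum_ka_k(\pi)^2\le2\eps\|c_*\|_\infty$. Differentiating along segments in $\M(\mu,\nu)$ shows that $\pi$ is optimal for the cost $2\sum_ka_k(\pi)f_k+\eps c_*$. By Theorem \ref{main} it is simplicial. So every weak neighborhood of $\pi^0$ contains a simplicial plan.
\end{proof}

\section{Absolute continuity on the irreducible components}\label{sec:pav}

We recall \cite[Theorem 2.1]{DT}. For $\mu\leqc\nu$ there is $\hat\pi\in\M(\mu,\nu)$, with a version of its kernel, having the following properties.
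\begin{itemize}
\item The relative interiors $I(x)$ of the sets $\overline{\conv}(\spt\hat\pi_x)$ form a partition of $\R^d$, and $x\in I(x)$.
\item The map $x\mapsto\overline{I(x)}$ is analytically measurable, hence Borel outside a $\mu$-null set.
\item Every plan in $\M(\mu,\nu)$ is concentrated on $\{(x,y):y\in\overline{I(x)}\}$.
\end{itemize}
The sets $I(x)$ are the cells of the paving. In this section $V_x$ and $r(x)$ refer to $\hat\pi$.

\begin{proof}[Proof of Theorem \ref{paving}]
Suppose that the conditional laws have nonzero singular parts with positive probability. The Lebesgue decomposition of kernels can be done measurably. So there is a Borel set of positive $\mu$-measure that meets each cell in a null set for the Lebesgue measure of that cell. By countable decomposition, it contains a compact set $K$ with $\lambda(K)>0$ such that, for some $k\ge1$, some coordinate projection $P:\R^d\to\R^k$ and some $\delta>0$:
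\begin{itemize}
\item $\mu\ge\delta\lambda|_K$, and $r\ge\delta$ on $K$;
\item for $x\in K$, $P|_{V_x}$ has an inverse $L_x:\R^k\to V_x$ of norm at most $1/\delta$.
\end{itemize}

Fix $e\in\R^k$ with $|e|\le\delta^2$. Apply Proposition \ref{seg} to $\hat\pi$ with $w(x)=L_xe$ and $C=\{v:Pv=e,\ |v|\le\delta\}$. By (i) and (iii), the measure
\[
\hat\pi+\frac\delta2\int\delta_x\otimes(\kappa_{x+v}+\kappa_{x-v}-2\hat\pi_x)\dd\Lambda
\]
belongs to $\M(\mu,\nu)$ and dominates $\frac\delta2\int\delta_x\otimes\kappa_{x+v}\dd\Lambda$. Hence $\kappa_{x+v}$ lives on $\overline{I(x)}$ for $\Lambda$-almost all $(x,v)$. Taking barycenters gives $v\in V_x$, and therefore $v=L_xe$.

The bound \eqref{stay} is uniform in $e$. So there is $t\in(0,1/2]$ with
\[
\lambda(\{x\in K:x+tL_xe\in K\})\ge\lambda(K)/2\qquad\text{for all }|e|\le\delta^2.
\]
By Fubini's theorem, some $x\in K$ satisfies $x+tL_xe\in K$ for a set of $e$ of positive measure. Lemma \ref{short} gives $x+L_xe\in\overline{I(x)}$, so the points $x+tL_xe$ lie in $I(x)$. Thus $K\cap I(x)$ is not a null set of its cell, a contradiction.
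\end{proof}

\section{Other cost functions}\label{sec:other}

\subsection{Differentiable cost functions}

\begin{proof}[Proof of Theorem \ref{first}]
By Lemma \ref{loc} we may assume that $\spt\pi$ is a compact subset of the open set where $\nabla_xc$ is continuous. Suppose that the $j$th coordinate of $Q_x\nabla_xc(x,\cdot)$ fails to be $\pi_x$-a.s.\ affine on a set of positive $\mu$-measure. Put $w(x)=r(x)Q_xe_j$ and apply Lemma \ref{split} to $g(x,y)=-\ip{w(x)}{\nabla_xc(x,y)}$. With
\[
a(x)=\int\nabla_xc(x,\cdot)\dd p_x,\qquad b(x)=\int\nabla_xc(x,\cdot)\dd q_x,
\]
we have $\ip w{a-b}<0$ on that set. Restrict to a compact subset on which $w$, $a$ and $b$ are nearly constant. We obtain an admissible triple $(K,C,w)$, with $C$ a ball, and $\theta>0$ such that
\[
\ip v{a(z)-b(z')}\le-2\theta\qquad(v\in C,\ z,z'\in K).
\]
The gradient $\nabla_xc$ is uniformly continuous near $\spt\pi$. So the $i$th summand of \eqref{S} equals $\ip v{a(z_i)-b(z_{i+1})}+o(1)$, uniformly as $s_{i+1}-s_i\to0$. This contradicts Corollary \ref{nogain}.
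\end{proof}

\subsection{The cost functions $\pm|x-y|$}

\begin{proof}[Proof of Theorem \ref{GKL}]
We first show that, for almost every $x$, either $\pi_x=\delta_x$ or $\pi_x(\{x\})=0$. This is clear if $\mu\wedge\nu=0$. Let $c=-|x-y|$, and suppose that $0<\pi_x(\{x\})<1$ on a set of positive measure. The same then holds for one of the compactly supported plans of Lemma \ref{loc}. For that plan, choose an admissible triple with $0\notin C$ and with the mass of the atom at $z$ bounded below for $z\in K$. Then $p_z=q_z=\delta_z$ are subkernels, and every summand of \eqref{S} equals $-2|v|$. This contradicts Corollary \ref{nogain}.

There is nothing to prove where $\pi_x=\delta_x$. After removing these points, $\pi$ is concentrated on the open set $\{x\ne y\}$. By Theorem \ref{first}, for almost every $x$ there is an affine map $A$ with
\begin{equation}\label{unit}
A(y)=\frac{y-x}{|y-x|}\qquad\pi_x\text{-a.s.}
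\end{equation}
We conclude by strict convexity of the ball, as in \cite{GKL}. Since $\pi_x$ has barycenter $x$, the unit vector in \eqref{unit} is not a.s.\ constant. Hence $|A(x)|=|\int A\dd\pi_x|<1$. By continuity $|A|=1$ on $\spt\pi_x$. So $x\notin\spt\pi_x$, and \eqref{unit} holds on all of $\spt\pi_x$.

Suppose that $y\in\spt\pi_x$ is a convex combination, with positive weights, of other points $y_i\in\spt\pi_x$. Then $A(y_i)=A(y)$ for all $i$. By \eqref{unit}, the points $x$, $y$ and $y_1$ are collinear. The affine map $A$ is constant on their line, which contradicts $|A(x)|<1$. So every point of $\spt\pi_x$ is extreme. The converse inclusion holds for any set.
\end{proof}

\subsection{The cost function $-\ip xy^2$}
Here we also use the finite variational lemma \cite[Lemma 1.11]{BJ}, in its version for $\R^d$ \cite{Za,BG}. It states that a compactly supported plan which is optimal for a continuous cost is concentrated on a Borel set $\Gamma$ with the following property. Every finitely supported measure on $\Gamma$ has minimal cost among the measures with the same marginals and the same conditional barycenters. We write $\Gamma_x=\{y:(x,y)\in\Gamma\}$.

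\begin{lem}\label{levels}
Let $\Gamma$ be a bounded set with this property for $c=-\ip xy^2$. For $\lambda$-almost every $x$ such that $\Gamma_x$ has affine hull $\R^d$, the function $\ip x\cdot$ is injective on $\Gamma_x$.
\end{lem}
\begin{proof}
Let $E$ be the set of exceptional $x$. For $x\in E$ choose affinely independent points $y_0,\dots,y_d\in\Gamma_x$ with $\ip x{y_0}=\ip x{y_1}$. Put
\[
J=\{i:\ip x{y_i}=\ip x{y_0}\},\qquad F=\conv\{y_i:i\in J\}.
\]
Choose a coordinate $k$ in which $y_0$ and $y_1$ differ, and a point $\bar y$ in the relative interior of $F$ whose $k$th coordinate $\gamma$ is rational. After a countable decomposition of $E$, we may assume that $J$, $k$ and $\gamma$ do not depend on $x$, and that all the simplices $\conv\{y_0,\dots,y_d\}$ contain a common ball. We cover $E$ by Lipschitz images of a null set, so these choices need not be measurable.

\emph{Step 1: a potential.} We claim that there are affine functions $a_x$ such that $P_x(y)=\ip xy^2-a_x(y)$ satisfies
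\begin{equation}\label{contact}
P_{x'}(y_i(x))\le P_x(y_i(x))\qquad(x,x'\in E,\ 0\le i\le d).
\end{equation}
The argument follows \cite[Appendix A]{BJ}. On a finite subset of $E$, such functions exist by linear programming duality. Fix $x_0\in E$, include it in the subset, and subtract $a_{x_0}$ from all $a_x$. By \eqref{contact} and boundedness of $\Gamma$, $a_x$ is then uniformly bounded above on the simplex of $x$ and below on the simplex of $x_0$. So it is uniformly bounded on the common ball. Tychonoff's theorem gives the claim.

The function $\psi=\sup_{x\in E}P_x$ is convex and finite, and $\psi(y_i)=P_x(y_i)$. Since $P_x$ is affine on $F$, we have $\psi=P_x$ on $F$. The gradient $\zeta=\nabla P_x$ is constant on $F$. As $P_x$ is convex, $\zeta\in\partial\psi(y)$ for all $y\in F$. Moreover
\begin{equation}\label{taylor}
P_x(z)=\psi(\bar y)+\ip\zeta{z-\bar y}+\ip x{z-\bar y}^2\qquad(z\in\R^d).
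\end{equation}

\emph{Step 2: a null set.} We use Minty's parametrization of $\partial\psi$. The proximal map $\Phi=(\mathrm{Id}+\partial\psi)^{-1}$ is $1$-Lipschitz on $\R^d$. Put $m(x)=\bar y+\zeta$. For small $|t|$,
\[
\Phi(m(x)+t(y_1-y_0))=\bar y+t(y_1-y_0).
\]
So at $m(x)$ the coordinate $\Phi_k$ has the value $\gamma$ and a nonzero directional derivative. A Lipschitz function has zero differential almost everywhere on each level set. Therefore $\lambda(m(E))=0$.

\emph{Step 3: $x$ is a piecewise Lipschitz function of $m(x)$.} Attach to $x\in E$ the data $(x,y_0,\dots,y_d,\bar y,\zeta)$. Fix $x_*\in E$, and let $x,x'\in E$ have data in a small neighborhood of those of $x_*$. Primes refer to $x'$, and the implied constants below depend only on the neighborhood. Put $\eta=|m(x)-m(x')|$. Monotonicity of $\partial\psi$ gives $|\bar y-\bar y'|\le\eta$ and $|\zeta-\zeta'|\le\eta$.

Write $\bar y=\sum_{i\in J}\beta_iy_i$. The weights $\beta_i$ are bounded below in the neighborhood. By \eqref{contact},
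\[
P_{x'}(\bar y)+\sum_{i\in J}\beta_i\ip{x'}{y_i-\bar y}^2=\sum_{i\in J}\beta_iP_{x'}(y_i)\le\psi(\bar y).
\]
By \eqref{taylor} for $x'$,
\[
\psi(\bar y)-P_{x'}(\bar y)\le\psi(\bar y)-\psi(\bar y')-\ip{\zeta'}{\bar y-\bar y'}\le\ip{\zeta-\zeta'}{\bar y-\bar y'}\le\eta^2.
\]
For $i\in J$ we have $\ip x{y_i-\bar y}=0$. With $z_i=y_i$ we conclude that
\begin{equation}\label{lip}
\ip{x'-x}{z_i-\bar y}=O(\eta).
\end{equation}

Now let $i\notin J$. By \eqref{contact}, $P_x-P_{x'}$ vanishes at some $z_i\in[y_i,y_i']$. The affine parts of \eqref{taylor} for $x$ and $x'$ differ by $O(\eta)$ at $z_i$, and $\bar y'=\bar y+O(\eta)$. Hence
\[
\ip{x'-x}{z_i-\bar y}\,\ip{x'+x}{z_i-\bar y}=O(\eta).
\]
The second factor is close to $2\ip{x_*}{y_i(x_*)-\bar y(x_*)}\ne0$. So \eqref{lip} holds for these $i$ too.

The points $z_0,\dots,z_d$ are close to the vertices of the simplex of $x_*$. Thus \eqref{lip} implies $|x'-x|=O(\eta)$. Countably many such neighborhoods cover all the data. So $E$ is a countable union of Lipschitz images of subsets of $m(E)$, and $\lambda(E)=0$.
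\end{proof}

\begin{proof}[Proof of Theorem \ref{square}, parts (1) and (2)]
An optimizer exists, because $\ip xy^2\le|x|^4+|y|^4$ makes the cost functional continuous on $\M(\mu,\nu)$. So (1) follows from (2) and Lemma \ref{half}. For (2) we may assume that $\pi$ is compactly supported. By Theorem \ref{first}, $y\mapsto\ip xyQ_xy$ agrees on $\spt\pi_x$ with an affine map $A$, for almost every $x$.

\emph{The case $\dim V_x=d$.} Let $N$ be the linear map of $\R^{1+d}$ with $N(1,y)=(\ip xy,A(y))$ for all $y$. For $y\in\spt\pi_x$, the vector $(1,y)$ is an eigenvector of $N$ with eigenvalue $\ip xy$. By Lemma \ref{levels}, these eigenvalues are distinct on $\Gamma_x\cap\spt\pi_x$. Eigenvectors with distinct eigenvalues are linearly independent, so this set is affinely independent. It is finite and has full $\pi_x$-measure, so it equals $\spt\pi_x$.

\emph{The case $\dim V_x=1$.} Let $w$ be a unit vector in $V_x$. If $\spt\pi_x$ has three or more points, the polynomial $t\mapsto\ip x{x+tw}\ip w{x+tw}$ is affine, that is, $\ip xw=0$. Suppose that this happens on a set of positive measure. The restriction $\pi'\in\M(\mu',\nu')$ of $\pi$ to these $x$ is optimal and satisfies $\ip x{y-x}=0$ a.s. Every $\pi''\in\M(\mu',\nu')$ satisfies
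\[
\int\ip xy^2\dd\pi''=\int|x|^4\dd\mu'+\int\ip x{y-x}^2\dd\pi''.
\]
Since $\pi'$ maximizes the left side, $\ip x{y-x}=0$ holds $\pi''$-a.s. Apply this to the plan $\hat\pi$ of Section \ref{sec:pav} for the normalized pair $(\mu',\nu')$. It shows that $\mu'$-almost every $x$ is the point of its cell closest to the origin. The conditional laws of $\mu'$ are then Dirac masses on cells of positive dimension. This contradicts Theorem \ref{paving}.
\end{proof}

\section{Counterexamples}\label{sec:ex}

As in \cite[Section 7.3]{BJ} and \cite{DM}, we certify optimality by exhibiting dual functions. We also use the following observation. If a coordinate has the same compactly supported law under $\mu$ and $\nu$, then every plan leaves it fixed, because its increment has variance zero.

\subsection{The cost function $-\ip xy^2$ for $d\ge3$}

\begin{proof}[Proof of Theorem \ref{square}, part (3)]
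Let $d=3$, $x^0=(1,0,1)$ and $z^0=(2,-1,2)$, and let $N$ be a large constant. For $x$ near $x^0$ put $s=s(x)=-x_2/x_1$. Define $b=b(x)$ implicitly by $b(x^0)=0$ and
\[
|x|^2-2bx_3=2-3s-3b-N(s^2+b^2).
\]
At $x^0$ we have $\nabla s=(0,-1,0)$ and $\nabla b=(-2,3,-2)$. The level curves of $(s,b)$ are arcs of circles with center $be_3$, lying in the plane $(s,1,0)^\perp$. Set
\begin{align*}
P_x(y)&=\ip x{y-be_3}^2+4(2sy_1-s^2y_2)+4(2by_3-b^2),\\
F_x&=\{(st,t,b):1/2\le t\le3/2\}.
\end{align*}
The function $P_x(y)-\ip xy^2$ is affine in $y$.

\emph{The segment $F_x$.} With $u=y_1-sy_2$ and $u'=y_3-b$,
\[
\frac{4y_1^2}{y_2}+4y_3^2-P_x(y)=\frac{4u^2}{y_2}+4u'^2-(x_1u+x_3u')^2.
\]
For $x$ near $x^0$ this is nonnegative when $1/2\le y_2\le3/2$, and it vanishes on $F_x$. So $P_{x'}\le P_x$ on $F_x$, for all $x,x'$ near $x^0$.

\emph{One more point.} At $x=x^0$,
\[
\nabla_xP_x(y)=2(y_1+y_3)\,y+8y_1\nabla s+(6y_3-2y_1)\nabla b.
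\]
This vanishes at $y=z^0$, where its Jacobian determinant in $y$ is $512$. Hence there is a smooth map $z$ with $z(x^0)=z^0$ such that $x$ is a critical point of $x'\mapsto P_{x'}(z(x))$.

The Hessian of $x\mapsto P_x(z^0)$ at $x^0$ has the form
\[
H-16N(\nabla s\otimes\nabla s+\nabla b\otimes\nabla b),
\]
with $H$ independent of $N$. The common kernel of $\nabla s$ and $\nabla b$ is tangent to the circle $\{x_2=0,\ |x|^2=2\}$. Along that circle, $P_x(z^0)=4(x_1+x_3)^2$ has a nondegenerate maximum at $x^0$. So the Hessian is negative definite for large $N$. Fix such an $N$. On a small closed ball $B$ around $x^0$, concavity gives $P_{x'}(z(x))\le P_x(z(x))$ for all $x,x'\in B$.

\emph{The plan.} Let $\xi\ne0$ be tangent at $x$ to the level curve of $(s,b)$. Differentiating in the direction $\xi$ gives
\[
\ip x{z(x)-be_3}\,\ip\xi{z(x)-be_3}=0,
\]
and the first factor is close to $4$. So $z(x)$ lies in the plane $be_3+\xi^\perp$, which also contains $x$ and $F_x$. Now $x^0$ is the midpoint of $z^0$ and $(0,1,0)$. After shrinking $B$, each $x\in B$ therefore lies in the relative interior of the triangle $\conv(F_x\cup\{z(x)\})$. Let $\pi_x$ be a small multiple of the uniform law on $F_x$ plus atoms at the three vertices, with total mass $1$ and barycenter $x$. Let $\mu$ be uniform on $B$.

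The continuous function $\psi=\max_{x\in B}P_x$ satisfies $P_x(y)\le\psi(y)$ on $B\times\R^3$, with equality $\pi$-a.s. So $\pi$ maximizes $\int P_x(y)\dd\pi$, and hence $\int\ip xy^2\dd\pi$, among the plans with its marginals.

For $d>3$, add independent uniform coordinates $x''$ that do not move. They change $\ip xy^2$ by a function that is affine in the first three coordinates of $y$. Its integral is the same for all plans.
\end{proof}

\subsection{Cost functions of the form $h(y-x)$}

\begin{pro}
Let $d\ge2$ and $h\in C^2(\R^d)$. There is a compactly supported plan with absolutely continuous first marginal that is optimal for $h(y-x)$ and is not simplicial.
\end{pro}
\begin{proof}
For a unit vector $w$ let $h_w(t)=h(tw)$. The function $w\mapsto h_w'(1)-2h_w'(0)+h_w'(-1)$ is continuous and odd, so it vanishes at some $w$. We keep the coordinates in $w^\perp$ fixed, independent and uniform. It then suffices to find an example on $\R$ for $k=h_w$. Subtracting a quadratic polynomial from $k$ does not change the optimizers, so we may assume that $k'$ vanishes at $-1$, $0$ and $1$.

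If $k'=0$ on $[-1,1]$, take $\mu$ uniform on $[0,1/2]$ and $\pi_x$ uniform on $[x-1/2,x+1/2]$. All plans with these marginals have the same cost.

Otherwise, replacing $w$ by $-w$ if needed, $k'(t_*)\ne0$ for some $t_*\in(0,1)$. Subtract $\eta\,(t+1/2)$ from $k'$, where $\eta$ is small and has the sign of $k'(t_*)$. Now $k'$ has alternating signs at $-1,0,t_*,1$. Let $L=\max_{[-2,2]}|k''|$. For $x$ in a small closed interval $B$ around $0$, the equation $k'(t)=Lx$ has a solution in each of $(-1,0)$, $(0,t_*)$ and $(t_*,1)$. Let $t_1(x),t_2(x),t_3(x)$ be the smallest ones.

If $y=x+t_i(x)$, then $x$ minimizes the convex function $x'\mapsto k(y-x')+Lx'^2/2$ on $B$. So every plan concentrated on these three graphs is optimal. As $t_1<0<t_3$, there is one with uniform first marginal on $B$ whose kernels charge all three points.
\end{proof}

\subsection{The hypothesis on the first marginal}

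\begin{pro}
For $d\ge2$ there are $\mu\leqc\nu$ such that $\mu$ vanishes on all Borel sets of Hausdorff dimension less than $d$, and no plan in $\M(\mu,\nu)$ is concentrated on countably many graphs.
\end{pro}
\begin{proof}
Let $X_1,X_3,\dots,X_d$ be independent and uniform on $[0,1]$. Let the $n$th binary digit of $X_2$ be the $n^2$th digit of $X_1$, and let $\mu$ be the law of $X$. A dyadic cube of side $2^{-n}$ has mass at most $2^{-dn+\sqrt n}$, which gives the first property.

Let $\nu$ be the law of $X+Ue_2$, with $U$ independent of $X$ and uniform on $[-1,1]$. Every plan fixes all coordinates but the second, and these coordinates determine $x$. So $\pi_x$ is the conditional law of $\nu$ given these coordinates, which is uniform on $[x-e_2,x+e_2]$.
\end{proof}

\end{document}
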